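# Self-shrinking planar networks have finitely many topological types and finitely many densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regular shrinkers model singularities of the curvature flow of planar networks. Hättenschweiler conjectured in 2007 that the number of their bounded regions has a universal upper bound. We prove this conjecture, with the bound 249. We also prove that all regular shrinkers consist of half-lines outside one fixed disc, and that their Gaussian densities form a finite set. The starting point is the comparison-geometry method of Ma, Muhammad and Møller.

## 1. Introduction

In this paper a **shrinker** is a connected graph $\Gamma$, properly embedded in $\mathbb R^2$, with finitely many edges and no end points, such that:

- every edge is a smooth solution of $\vec k+x^\perp=0$;
- at every junction at least three edges meet, their outgoing unit tangents sum to zero, and the angles between these tangents are multiples of $60^\circ$.

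The tangents at a junction are distinct, by uniqueness for the ODE. So a junction has three angles of $120^\circ$, or four angles $60^\circ,120^\circ,60^\circ,120^\circ$, or six angles of $60^\circ$. A shrinker is **regular** if all its junctions are triple. We allow the other two types because they arise in limits of regular networks when edges collapse.

A *region* is a component of $\mathbb R^2\setminus\Gamma$. Let $N$ be the number of bounded regions and $\ell$ the number of unbounded ends, which are half-lines. The *Gaussian density*, or entropy, of $\Gamma$ is
$$\Theta(\Gamma)=\frac1{\sqrt{2\pi}}\int_\Gamma e^{-|x|^2/2}\,ds .$$

Hättenschweiler conjectured that $N$ is bounded above on the class of regular shrinkers ([H, Conjecture 3.26], as recorded in [BHM, §5]).

### Previous results

- Without junctions, the only shrinkers are the lines through the origin and the unit circle (Abresch–Langer [AL]).
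- Tree-like shrinkers consist of half-lines from the origin (Ilmanen–Neves–Schulze [INS]).
- Regular shrinkers with $N=1$ were classified by Chen and Guo [CG]; see also [S+] for the lens.
- Baldi, Haus and Mantegazza [BHM] excluded theta-shaped shrinkers and showed that at most one region has exactly two sides.
- Chang and Lue [CL] proved that there is exactly one regular shrinker with $N=2$, up to rotation.

Numerical examples with more regions, due to Hättenschweiler and Ilmanen, appear in the appendix of [MNPS]. To my knowledge, no universal bound was known for $N$, for $\ell$, or for $\Theta$.

### New results

**Theorem A.** *Every shrinker satisfies*
$$N+\ell\le 249,\qquad \ell\le 89,\qquad \Theta(\Gamma)<442,$$
*and has at most $496$ junctions. In particular, Hättenschweiler's conjecture holds, and there are only finitely many shrinkers up to homeomorphism of the plane.*

**Theorem B.** *(i) There is $R_*<\infty$ such that all junctions and all compact edges of all shrinkers lie in the disc $B_{R_*}$.*

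*(ii) The set of Gaussian densities of shrinkers is finite.*

The constants in Theorem A are not optimized, and $R_*$ is not explicit. We do not prove the stronger conjecture, mentioned in [C], that there are finitely many regular shrinkers up to rotation. We also do not decide whether a regular shrinker can have more than five half-lines [MNP].

### Method

Ma, Muhammad and Møller [MMM] bounded the entropy of rotationally symmetric self-shrinking hypersurfaces. Their profile curves are geodesics of a conformal metric whose curvature has a positive lower bound. That metric is incomplete, but the domain enclosed by a closed geodesic is a complete Alexandrov space, so Toponogov's theorem applies to it.

We apply this idea to each region of a network, in the metric
$$g=2e^{-|x|^2}|dx|^2 .$$
Gauss–Bonnet alone does not bound $N$, because $g$ has infinite total curvature. The decisive fact is that $g$ has curvature at least $1$, while infinity lies at distance $\sqrt\pi>\pi/2$ from the origin. In Section 3 this forces any region that stretches from near the origin to far away to be wide near the origin. Section 4 reduces Theorem A to this statement by a counting argument. Section 5 deduces Theorem B using subanalytic geometry.

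## 2. Preliminaries

By [AL] we may assume that $\Gamma$ has at least one junction. All discs $B_R$ are Euclidean and centred at the origin.

### Edges

The solutions of $\vec k+x^\perp=0$ are the geodesics of $g$. The curvature of $g$ satisfies
$$K=e^{|x|^2}\ge1,\qquad K\,dA_g=2\,dx .$$
In polar coordinates $(R,\theta)$, the $g$-distance from the origin is
$$\rho(R)=\sqrt2\int_0^Re^{-s^2/2}\,ds,\qquad \rho(\infty)=\sqrt\pi .$$

On an oriented curve, let $\psi$ be the counterclockwise angle from the position vector to the tangent. Along an edge, in Euclidean arclength,
$$R'=\cos\psi,\qquad \theta'=R^{-1}\sin\psi,\qquad \psi'=(R-R^{-1})\sin\psi .$$
Hence the Abresch–Langer integral
$$c=h(R)\sin\psi,\qquad h(R)=Re^{-R^2/2},\tag{1}$$
is constant on each edge. The function $h$ increases on $[0,1]$ and decreases on $[1,\infty)$.

If $c=0$, the edge lies on a line through the origin and is called *radial*. Otherwise the edge is compact and avoids the origin. Unless stated otherwise, non-radial edges are oriented counterclockwise, so that
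$$c>0,\qquad 0<\psi<\pi,\qquad \frac{d\psi}{d\theta}=R^2-1.\tag{2}$$
Since the tangents at a junction sum to zero, $c$ obeys *Kirchhoff's law*: at each junction, the sum of $c$ over incoming edges equals the sum over outgoing edges.

The next lemma is a version of the star-shapedness lemma of [CL].

**Lemma 1.** *The region on the left of a non-radial edge is bounded. Every compact edge borders a bounded region.*

*Proof.* The numbers $c$ form a positive circulation on the directed graph of non-radial edges. So every such edge lies on a simple directed cycle. On this cycle $\theta$ strictly increases, so it is a radial graph enclosing the origin, with its interior on the left. This proves the first claim.

For a compact radial edge, take an endpoint farthest from the origin. This junction lies on a non-radial edge, hence on such a cycle. The radial edge enters the interior of that cycle. ∎

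### Regions

A bounded region $F$ is an open disc, since $\Gamma$ is connected. Let $\hat F$ be its completion in the intrinsic $g$-metric. It is a compact disc with geodesic sides. Each corner has interior angle $\pi-w\pi/3$, where $w\in\{1,2\}$ is called its *weight*.

Let $m(F)$ be the total weight and $|F|$ the Euclidean area. Gauss–Bonnet gives the classical von Neumann–Mullins relation $2|F|+m(F)\pi/3=2\pi$. Therefore
$$m(F)\le5,\qquad |F|\ge\pi/6.\tag{3}$$

By a *convex polygon* we mean a compact disc, locally isometrically immersed in $(\mathbb R^2,g)$, with geodesic sides and interior angles at most $\pi$. Each $\hat F$ is one. A convex polygon is locally isometric to convex subsets of small convex balls. As in [MMM, §3], the globalization theorem [BBI, Theorem 10.3.1] makes it an Alexandrov space of curvature at least $1$. We use the following standard facts about it.

- **(P1)** Any two points are joined by a shortest path, of length at most $\pi$. This path is a geodesic. It either lies in the boundary or meets the boundary at most at its endpoints.
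- **(P2)** The angles of a triangle of shortest paths are at least those of the Euclidean triangle with the same side lengths. If the perimeter is less than $2\pi$, the same holds for the comparison triangle on the unit sphere.
- **(P3)** The boundary has length at most $2\pi$ [Pe, §3.3.5]. The case without corners is [MMM, Theorem 3.1].

By Lemma 1 and (P3), every compact edge has $g$-length at most $2\pi$. A half-line has $g$-length at most $2\sqrt\pi$. Since $\Theta$ is the total $g$-length divided by $2\sqrt\pi$, (P3) also gives
$$\Theta(\Gamma)\le\sqrt\pi\,N+\ell.\tag{4}$$

## 3. Long regions are wide near the origin

Call a bounded region *long* if it contains points $x_0,y_0$ with $|x_0|>\sqrt{10}$ and $|y_0|<1/40$.

**Proposition 2.** *A shrinker has at most $17$ long regions.*

*Proof.* Fix $r\in(0.05,\,0.0501)$ such that $\partial B_r$ avoids the junctions and is transverse to the edges. We show that each long region $F$ contains an arc of $\partial B_r$ of angle greater than $0.35$. This suffices, since $18\cdot0.35>2\pi$.

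Suppose that $F$ contains no such arc. The circle cuts $\hat F$ along finitely many disjoint crosscuts, which together separate $x_0$ from $y_0$. Since $\hat F$ is a disc, one of them, $\Lambda$, already separates these points. Let $a,a'$ be its endpoints, and let $\gamma$ be a shortest path in $\hat F$ from $a$ to $a'$. The $g$-length $L$ of $\gamma$ is at most that of $\Lambda$, so
$$L\le0.35\sqrt2\,re^{-r^2/2}<0.025 .\tag{5}$$
On $\gamma$ we have $\rho\le\sqrt2\,r+L/2<0.084$. Also
$$\rho(\sqrt{10})\ge\sqrt\pi-e^{-5}/\sqrt5>1.769 .$$
Therefore
$$\operatorname{dist}(x_0,\gamma)>1.685>\pi/2.\tag{6}$$

**Step 1: $\gamma$ separates $x_0$ from $y_0$.** Where $\rho<0.084$, Euclidean lengths are smaller than $g$-lengths. So the loop $\Lambda\cup\gamma$ lies in the Euclidean disc of radius $1/40$ about $a$. Both $x_0$ and $y_0$ lie outside this disc. Thus a generic path in $F$ from $x_0$ to $y_0$ crosses the loop an even number of times. It crosses $\Lambda$ an odd number of times, so it also crosses $\gamma$ an odd number of times.

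By (P1), $\gamma$ cuts $\hat F$ into two convex polygons $X\ni x_0$ and $Y\ni y_0$. Let $\beta,\beta'$ be the angles of $Y$ at $a,a'$. The angles of $X$ there are $\pi-\beta$ and $\pi-\beta'$.

**Step 2: $\beta+\beta'\le\pi$.** By (6) there is $x_1\in X$ with $s:=d_X(x_1,a)=1.65$. Then $s':=d_X(x_1,a')$ satisfies $|s-s'|\le L$. Hence $\pi<s+s'$ and $s+s'+L<2\pi$.

Let $\alpha,\alpha'$ be the angles adjacent to the side of length $L$ in the spherical triangle with sides $s,s',L$. The law of cosines gives
$$\cos\alpha+\cos\alpha'=\frac{\sin(s+s')\,\bigl(\cos(s-s')-\cos L\bigr)}{\sin s\,\sin s'\,\sin L}\le0 .$$
So $\alpha+\alpha'\ge\pi$. By (P2) in $X$, we have $\alpha\le\pi-\beta$ and $\alpha'\le\pi-\beta'$. The claim follows.

**Step 3: $\beta+\beta'>\pi-0.72$.** The distances from $y_0$ to $a$ and to $a'$ are at least
$$\rho(r)-\rho(1/40)\ge D:=\tfrac12\sqrt2\,re^{-r^2/2}.$$
By (5), the Euclidean comparison angle at $y_0$ of the triangle $y_0aa'$ is at most
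$$2\arcsin\frac{L}{2D}\le2\arcsin0.35<0.72 .$$
Now apply (P2) in $Y$ to the other two angles.

**Step 4: $\int_YK\,dA_g<0.325$.** A shortest path in $\hat F$ from $x_0$ to a point of $Y$ meets $\gamma$ and has length at most $\pi$. By (6), on $Y$ we therefore have
$$\rho<0.084+\pi-1.685<1.55 .$$
On the other hand,
$$\rho(1.6)\ge\sqrt2\Bigl(1.6-\frac{1.6^3}{6}+\frac{1.6^5}{40}-\frac{1.6^7}{336}\Bigr)>1.55 .$$
So $K<e^{2.56}<13$ on $Y$.

To bound the area of $Y$, write $g=ds^2+J(s,\varphi)^2d\varphi^2$ in geodesic polar coordinates at $x_0$. Follow each geodesic only while it stays in $F$ and minimizes distance in $\hat F$. These coordinates cover $F$ up to a null set. Since $K\ge1$, the ratio $J/\sin s$ is nonincreasing in $s$.

Consider the directions $\varphi$ whose geodesics reach $\gamma$ within this coordinate domain. Let $s_0(\varphi)$ be the first time they do so. By (6), $s_0>\pi/2$. Integrating over these directions gives
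$$\operatorname{Area}_g(Y)\le\int\frac{J(s_0,\varphi)}{\sin s_0}\int_{s_0}^\pi\sin s\,ds\,d\varphi
=\int J(s_0,\varphi)\cot\frac{s_0}2\,d\varphi\le\int J(s_0,\varphi)\,d\varphi\le L .$$
The last inequality holds because the length element of $\gamma$ is at least $J\,|d\varphi|$. Thus $\int_YK\,dA_g<13L<0.325$.

**Conclusion.** Let $m_Y$ be the total weight of the corners of $Y$ other than $a$ and $a'$. Gauss–Bonnet gives
$$\int_YK\,dA_g+m_Y\frac\pi3=\beta+\beta'.$$
The integral is positive, so Step 2 forces $m_Y\le2$. Steps 3 and 4 now give
$$\pi-0.72<\frac{2\pi}3+0.325 .$$
This says $\pi/3<1.045$, which is false. ∎

## 4. Proof of Theorem A

### Indices

Traverse the boundary of each region with the region on the left. Away from the origin, define the *index*
$$j=\lfloor3\psi/\pi\rfloor\pmod 6 .$$
At a corner of weight $w$, the index jumps from some $i$ to $i+w$. We say that the corner *passes* the levels $i+1,\dots,i+w$. Let $t(F)$ be the total number of passes of levels $1$ and $2$ by the corners of $F$. Corners at the origin are ignored.

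**Lemma 3.** *Summing over the bounded regions, we have*
$$\ell+\sum_F\bigl(2-t(F)\bigr)\le6.\tag{7}$$

*Proof.* Let $v\ne0$ be a junction, of degree $d_v$.

- If $d_v=3$, its corners pass the levels $0,2,4$ or the levels $1,3,5$, once each.
- If $d_v=4$, they pass every level once.
- If $d_v=6$, they pass every level twice.

So in all cases $v$ contributes exactly $d_v-2$ passes of levels $1$ and $2$.

A corner passing level $1$ has outgoing index $1$ or $2$. A corner passing level $2$ has incoming index $1$, or else it also passes level $1$. In either case its region lies on the left of a counterclockwise non-radial edge, and is bounded by Lemma 1.

Euler's formula gives
$$\sum_v(d_v-2)=2N+\ell-2.\tag{8}$$
A junction at the origin contributes at most $4$ to this sum. Hence $\sum_Ft(F)\ge2N+\ell-6$. ∎

Call a bounded region *central* if its closure contains the origin. We claim that
$$\sum_{F\text{ central}}\bigl(t(F)-2\bigr)\le6.\tag{9}$$
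If $0\notin\Gamma$, there is at most one central region, and (9) follows from (3). If $0\in\Gamma$, each central region has a sector at the origin of angle $k_F\pi/3$, with $k_F\in\{1,2,3\}$. This sector accounts for weight $3-k_F$, so $t(F)\le2+k_F$ by (3). Since $\sum k_F\le6$, we get (9).

Now let $F$ be a bounded non-central region. Around $\partial\hat F$ the tangent turns by $2\pi$, while the position vector has winding number zero. So $\psi$ increases by $2\pi$. Hence for each $i\in\mathbb Z/6$, the step from index $i-1$ to index $i$ is made exactly once, counted with sign.

The steps $5\to0$ and $2\to3$ cannot occur along an edge, in either direction, because on an edge $\sin\psi$ vanishes either identically or nowhere. Thus exactly one corner passes level $0$, and exactly one passes level $3$. These corners are distinct, since weights are at most $2$. They split $\partial\hat F$ into two chains:

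- the *outer chain*, where $0\le\psi<\pi$ and $j\in\{0,1,2\}$;
- the *inner chain*, where $\pi\le\psi<2\pi$ and $j\in\{3,4,5\}$.

Let $b(F)$ count the passes of levels $4$ and $5$. For an edge $e$ of a chain, let $\Delta j(e)$ be its final index minus its initial index. Then
$$t(F)+b(F)=m(F)-2\le3,\qquad \sum_{\text{outer}}\Delta j=2-t(F),\qquad\sum_{\text{inner}}\Delta j=2-b(F).\tag{10}$$

### Falling edges and special regions

Call a non-radial edge *falling* if, in its counterclockwise orientation, its final index is smaller than its initial index. A falling edge starts with $\psi\ge\pi/3$ and ends with $\psi<2\pi/3$. Since $\psi$ decreases somewhere on it, it meets the open unit disc, by (2).

Call a bounded region *special* if it is central or lies on the left of a falling edge. Let $P$ be the number of special regions.

**Lemma 4.** *We have $N+\ell\le3P+18$ and $\ell\le P+12$.*

*Proof.* Let $C$ be the number of central regions. Among the bounded non-central regions, let $A$ count those with $t\le1$, let $B$ count those with $t\ge2$, and let $B'$ count those with $t=3$. By (7), (9) and (10),
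$$\ell+A\le B'+12 .$$
By (10), a non-central region with $t=3$ has a falling edge in its outer chain, so it is special. Thus
$$C+B'\le P .$$

A non-central region with $t\ge2$ has $b\le1$. By (10), its inner chain contains an edge with $\Delta j>0$. Reversing this edge replaces $\psi$ by $\psi-\pi$ and exchanges its ends. So the edge is falling, and the region lies on its right. Hence $B$ is at most the number of falling edges.

Each falling edge has a special region on its left, by Lemma 1. Let $f(F)$ be the number of falling edges with $F$ on the left. The corner of $F$ at the start of such an edge has outgoing index $1$ or $2$, so it contributes to $t(F)$. Thus $f(F)\le t(F)$.

If $F$ is special and non-central, consider also the corner at the end of the last falling edge of the outer chain. It is distinct from those starting corners. Its incoming index is $0$ or $1$, so it too contributes to $t(F)$. Hence $f(F)\le t(F)-1\le2$. Together with (9), this gives
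$$B\le\sum_{F\text{ special}}f(F)\le2P+6 .$$
Since $N=C+A+B$, the three displayed inequalities prove the lemma. ∎

**Lemma 5.** *A special region is either long or contained in $\overline B_{\sqrt{10}}$.*

*Proof.* This is clear for central regions. Let $F$ be special and non-central. Let $x_0\in\hat F$ maximize $R$, and suppose that $R(x_0)>\sqrt{10}$.

At any point of the inner chain other than its two ends, the outward radial direction belongs to the closed tangent sector of $\hat F$. So $x_0$ lies on the closed outer chain. That chain contains a falling edge $e_0$, and $e_0$ contains a point $z$ with $R(z)<1$.

Suppose first that $z$ precedes $x_0$. Consider the part of the chain from the start of $e_0$ to $x_0$. Each of its edges starts with $\psi\ge\pi/3$. For $e_0$ this holds because it is falling. For the others it holds because $\psi$ jumps up by at least $\pi/3$ at a corner.

Let $z_1$ be the last point before $x_0$ at which $R=1$. From $z_1$ to $x_0$ the angle $\psi$ is nondecreasing, both along edges and at corners. On arrival at $x_0$ we have $\psi\le\pi/2$, by maximality of $R$. So $\sin\psi$ increases at each corner in between, and by (1) so does $c$. The edge $e$ along which we leave $z_1$ therefore satisfies
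$$c(e)\le h(R(x_0))<h(\sqrt{10})<0.0214 .$$

Since $\psi\le\pi/2$ at $z_1$, this and (1) give $\psi<\pi/3$ there. But $e$ starts with $\psi\ge\pi/3$. So there is a last point $y_0$ of $e$ before $z_1$ at which $\psi=\pi/3$. The radius increases from $y_0$ to $z_1$, so $R(y_0)<1$. Moreover,
$$h(R(y_0))=\tfrac2{\sqrt3}\,c(e)<0.0248<h(1/40).$$
Thus $R(y_0)<1/40$. Points of $F$ near $x_0$ and $y_0$ show that $F$ is long.

If $z$ follows $x_0$, use the part of the chain from $x_0$ to the end of $e_0$. Each of its edges ends with $\psi\le2\pi/3$. Reflect it in a line through the origin and reverse its direction. This replaces $\psi$ by $\pi-\psi$, and the same argument applies. ∎

### End of the proof

By (3), at most $10\pi/(\pi/6)=60$ regions lie in $\overline B_{\sqrt{10}}$. Lemma 5 and Proposition 2 give $P\le60+17=77$. Lemma 4 then gives $N+\ell\le249$ and $\ell\le89$.

By (8) there are at most $496$ junctions. By (4), $\Theta\le249\sqrt\pi<442$. Finally, connected plane graphs with a bounded number of edges fall into finitely many classes under homeomorphisms of the plane. This proves Theorem A. ∎

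## 5. Proof of Theorem B

Theorem A does not by itself keep junctions or compact edges from escaping to infinity along a sequence of shrinkers. An edge that turns around at a large radius $R$ has $c=h(R)$, which is exponentially small, and it sweeps out an angle of order $R^{-2}$. We show that the rest of the network, which depends analytically on finitely many parameters, cannot match such data.

### An analytic lemma

We use the following standard facts about bounded subanalytic sets [BM, DM].

- They have finitely many components, and each component is connected by piecewise analytic paths.
- The analytic curve selection lemma holds, and subanalytic families of nonempty sets have subanalytic selections.
- *Łojasiewicz inequality.* If $f$ is analytic near a compact subanalytic set $S$ and $Z=S\cap\{f=0\}$ is nonempty, then $\operatorname{dist}(\cdot,Z)\le C|f|^\eta$ on $S$ for some $C,\eta>0$.
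- *Puiseux's theorem with a parameter* [Pa]. Let $I$ be an interval, and let $f:I\times(0,1)\to\mathbb R^n$ have bounded subanalytic graph. Then there are an open subinterval $I'$, an integer $\nu\ge1$ and $\delta>0$ such that $f(s,\tau^\nu)$ extends analytically from $I'\times(0,\delta)$ to $I'\times(-\delta,\delta)$.

The next lemma is related to the fact that normal cones of subanalytic isotropic sets are isotropic [KS, Chapter 8]. We prove it directly.

**Lemma 6.** *Let $\mathcal M$ be a compact subanalytic set. Let $\mathcal L$, $c=(c_1,\dots,c_q)$ and $\omega=(\omega_1,\dots,\omega_q)$ be analytic near $\mathcal M$, with all $c_e,\omega_e\ge0$ on $\mathcal M$. Put $|c|=\sum c_e$. Suppose that*
$$d\mathcal L=-\sum_ec_e\,d\omega_e\tag{11}$$
*along every $C^1$ path in $\mathcal M$. Then for no $\kappa>0$ is there a sequence in $\mathcal M$ along which*
$$\omega\to0,\qquad c_1\ge\kappa|c|>0,\qquad |c|^\eta=o(\omega_1)\ \text{ for every }\eta>0 .$$

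*Proof.* Suppose that such a sequence exists. Put
$$S=\{y\in\mathcal M: c_1\ge\kappa|c|>0\},\qquad S_0=\overline S\cap\{c=0\}.$$
The set $S_0$ is nonempty by compactness. By the Łojasiewicz inequality, the points of the sequence lie within $o(\omega_1)$ of $S_0$. So $S_0$ contains a sequence with $\omega\to0$ and $\omega_1>0$.

Curve selection gives an analytic curve $y(s)\in S_0$, $0\le s<\varepsilon$, with $\omega(y(0))=0$ and $\omega_1(y(s))>0$ for $s>0$. Each $\omega_e(y(s))$ is analytic, nonnegative, and zero at $s=0$. So on some compact interval $I$ of small positive $s$,
$$\frac d{ds}\omega_e(y(s))\ge0\ \text{ for all }e,\qquad\frac d{ds}\omega_1(y(s))>0.\tag{12}$$

Choose $f(s,\tau)\in S$ subanalytically, with $|f(s,\tau)-y(s)|<\tau$. Puiseux's theorem yields an analytic map $\Phi$ on $I'\times(-\delta,\delta)$ with $\Phi(s,0)=y(s)$ and $\Phi(s,\tau)\in S$ for $\tau>0$. Expand
$$c(\Phi(s,\tau))=\tau^n\,\hat c(s)+O(\tau^{n+1}),\qquad n\ge1,\quad\hat c\not\equiv0 .$$
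Then all $\hat c_e\ge0$, and $\hat c_1\ge\kappa|\hat c|$.

Pull back (11) by $\Phi$ and take the exterior derivative. This gives
$$\sum_e\partial_\tau c_e\,\partial_s\omega_e=\sum_e\partial_sc_e\,\partial_\tau\omega_e .$$
The right side is $O(\tau^n)$. Comparing coefficients of $\tau^{n-1}$, we get
$$\sum_e\hat c_e(s)\,\frac d{ds}\omega_e(y(s))=0 .$$
At any $s$ with $\hat c(s)\ne0$, this contradicts (12). ∎

### Truncated networks

Fix $R_1\ge2$ and a finite graph $G$ with oriented edges. Let $\mathcal M(G,R_1)$ be the set of the following data:

- a point of $\overline B_{R_1}$ for each vertex;
- a unit vector and a length $l_e\in[0,\,2\pi e^{R_1^2/2}]$ for each edge;
- a number $\theta_i\in[-2\pi,2\pi]$ for each leaf $i$.

We impose three conditions.

1. The solution of $\vec k+x^\perp=0$ that starts at the initial vertex of $e$, in the given direction, reaches the final vertex after Euclidean length $l_e$.
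2. At each vertex other than a leaf, the outgoing unit tangents sum to zero.
3. The leaf $i$ has polar coordinates $(R_1,\theta_i)$.

We do not require embeddedness, and edges of length zero are allowed. Solutions of the ODE exist for all Euclidean arclengths and depend analytically on their initial data. So $\mathcal M(G,R_1)$ is compact and semianalytic.

Define the analytic functions
$$\mathcal L=\sum_e\int_ee^{-|x|^2/2}\,ds,\qquad p_i=h(R_1)\sin\psi_i ,$$
where $\psi_i$ refers to the unit tangent at the leaf $i$ that points out of its edge. The first variation formula and conditions 2 and 3 give
$$d\mathcal L=\sum_ip_i\,d\theta_i\tag{13}$$
along every $C^1$ path in $\mathcal M(G,R_1)$.

If $\partial B_{R_1}$ is transverse to a shrinker $\Gamma$ and avoids its junctions, then $\Gamma\cap\overline B_{R_1}$ defines a point of some $\mathcal M(G,R_1)$. The bound on $l_e$ holds because all edges have $g$-length at most $2\pi$.

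### Proof of (i)

Every junction other than the origin lies on a non-radial edge, and compact radial edges are segments between junctions. So it suffices to bound the non-radial edges. Suppose that $\Gamma_n$ is a sequence of shrinkers whose non-radial edges reach radii tending to infinity.

**Step 1: cutting.** By Theorem A, we may pass to a subsequence and label edges and junctions so that each $c(e)$ converges, and each junction converges or tends to infinity. Choose $R_1\ge2$ such that the finite limits of junctions lie in the open disc $B_{R_1}$, and $h(R_1)$ is smaller than every positive limit of the $c(e)$.

For large $n$ there is no junction on $\partial B_{R_1}$. By (1), the edges that meet $\{R\ge R_1\}$ have $c\to0$, so they cross $\partial B_{R_1}$ almost orthogonally. Their Euclidean curvature is bounded near this circle, so successive crossings on an edge are separated by a definite $g$-length. The number of crossings is therefore bounded.

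Pass to a subsequence on which the network cut along $\partial B_{R_1}$ has a fixed combinatorial type, including orientations. Let $G$ be the inner graph. In the outer part, discard the unbounded pieces, which are radial, and label the remaining pieces of edges $1,\dots,q$. Let $c_e\ge0$ be the constant (1) on the piece $e$, and let $\omega_e\ge0$ be the increase of $\theta$ along it. Radial pieces are oriented arbitrarily and have $c_e=\omega_e=0$. For large $n$ we have $|c|>0$, and $|c|\to0$.

**Step 2: $\omega\to0$.** On a non-radial outer piece, $\psi$ is increasing, by (2). Fix $T>R_1$. Where $R\le T$ we have $\sin\psi\le c_e/h(T)$. So for large $n$,
$$\omega_e=\int_e\frac{d\psi}{R^2-1}\le\frac23\arcsin\frac{c_e}{h(T)}+\frac\pi{T^2-1}.$$
Letting $n\to\infty$ and then $T\to\infty$ gives $\omega_e\to0$. In particular, for large $n$, the angle $\theta$ has a continuous branch with values in $[-2\pi,2\pi]$ on each component of the outer part.

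**Step 3: a piece with large $c_e$ and large $\omega_e$.** Start from a piece with the largest $c_e$. Extend it forwards and backwards along non-radial pieces, always choosing one with the largest $c$. By Kirchhoff's law, each step loses a factor of at most $3$. No piece repeats, since $\theta$ is single-valued and strictly increasing along the path. We obtain a directed path from $\partial B_{R_1}$ to $\partial B_{R_1}$ whose pieces satisfy
$$\kappa_0|c|\le c_e\le|c|,\qquad\kappa_0=3^{-q}/q.\tag{14}$$
The path starts with $\psi=o(1)$ and ends with $\psi>\pi/2$.

Put $\delta=\kappa_0/4$. At a junction, $\psi$ changes by a multiple of $\pi/3$. Suppose the path arrives at a junction with $\psi<\delta$ and this change is nonzero. Then it leaves with $\sin\psi\ge1/2$. By (1), the ratio of the incoming constant to the outgoing one is less than $2\delta<\kappa_0$, contradicting (14).

So $\psi$ rises continuously from $o(1)$ to $\delta$. Hence it increases by at least $\delta/(2q)$ on some piece of the path. After passing to a subsequence and relabelling, this is the piece $1$. On it we have $\kappa_0|c|\le c_1\le h(R)\le e^{-R^2/4}$. Thus (2) gives
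$$\omega_1\ge\frac{\delta}{8q\,\log\bigl(1/(\kappa_0|c|)\bigr)}.\tag{15}$$
In particular, $|c|^\eta=o(\omega_1)$ for every $\eta>0$.

**Step 4: contradiction.** Enlarge $\mathcal M(G,R_1)$ by adding a variable $\theta_v\in[-2\pi,2\pi]$ for each outer junction $v$, and a variable $c_e\in[0,1]$ for each $e=1,\dots,q$. Define $\omega_e=\theta_{\mathrm{end}(e)}-\theta_{\mathrm{start}(e)}$. Impose $\omega_e\ge0$ and
$$\sum_{\mathrm{start}(e)=v}c_e-\sum_{\mathrm{end}(e)=v}c_e=\begin{cases}p_v&\text{if $v$ is a leaf of $G$,}\\0&\text{if $v$ is an outer junction.}\end{cases}$$
We impose no differential equation on the outer part. The result is a compact semianalytic set $\mathcal M$.

Substituting these relations into (13) gives (11). For large $n$, each $\Gamma_n$ defines a point of $\mathcal M$. By Step 2, (14) and (15), this sequence of points contradicts Lemma 6. This proves (i). ∎

### Proof of (ii)

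As in [MMM, §4], we now combine compactness with analyticity. Fix $R_1>\max(R_*,2)$. Outside $B_{R_1}$ every shrinker consists of $\ell$ radial half-lines. By Theorem A, its part inside $\overline B_{R_1}$ defines a point of one of finitely many compact semianalytic sets
$$\mathcal M(G,R_1)\cap\{p_i=0\text{ for all }i\}.$$
By (13), $\mathcal L$ is constant on each of the finitely many components of each of these sets. Since
$$\sqrt{2\pi}\,\Theta(\Gamma)=\mathcal L+\ell\int_{R_1}^\infty e^{-s^2/2}\,ds$$
and $\ell\le89$, the density takes finitely many values. ∎
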